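\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,fullpage}
\usepackage[colorlinks]{hyperref}
\theoremstyle{definition}
\newtheorem{df}{Definition}[section]
\theoremstyle{plain}
\newtheorem{thm}[df]{Theorem}
\newtheorem{pp}[df]{Proposition}
\newtheorem{co}[df]{Corollary}
\newtheorem{lm}[df]{Lemma}
\numberwithin{equation}{section}
\newcommand{\B}{\mathcal B}
\newcommand{\Hi}{\mathcal H}
\newcommand{\Oc}{\mathcal O}
\newcommand{\Pc}{\mathcal P}
\newcommand{\Zc}{\mathcal Z}
\newcommand{\G}{\mathscr G}
\newcommand{\Db}{\mathbb D}
\newcommand{\Ab}{\mathbb A}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\bt}{{\boldsymbol\theta}}
\newcommand{\bk}[1]{\langle #1\rangle}
\newcommand{\wh}{\widehat}

\title{Bisognano-Wichmann property for twist fields and modular invariance of two-dimensional conformal nets}
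\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\setcounter{section}{-1}
\maketitle

\begin{abstract}
Given a two-dimensional diffeomorphism covariant net $\B$ with finite torus partition function $Z$, we prove that $Z(-1/\tau)=Z(\tau)$ if and only if $\B$ satisfies Haag duality for unions of two double cones. No rationality or finite index assumption is made. The proof uses a Bisognano-Wichmann theorem for the twist fields of $\B\otimes\B$. As applications, we show that Haag duality for any finite number of double cones can be read off from the energy spectrum, and that it forces $c-\bar c\in8\mathbb Z$.
\end{abstract}

\tableofcontents

\section{Introduction}

There are two standard ways of saying that a two-dimensional conformal field theory contains all the local fields it should. The first is Euclidean. The partition function
\begin{align*}
Z(\tau)=\Tr\big(q^{L_0-c/24}\,\bar q^{\,\bar L_0-\bar c/24}\big),\qquad q=e^{2\pi i\tau},
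\end{align*}
should be invariant under $\tau\mapsto-1/\tau$. This is the starting point of Cardy's work \cite{Car86} and of the modular bootstrap. The second belongs to real time. For two strictly spacelike separated double cones, every operator commuting with the observables of the spacelike complement should be generated by the observables of the two cones. A net with this form of Haag duality is called \textbf{complete}. Rehren \cite{Reh01} suggested that modular invariance and completeness are the same condition. The goal of this article is to prove that they are.

Let us recall what is known. Suppose that $\B$ is a finite index extension of a tensor product of completely rational chiral nets \cite{KLM01}. Then $\B$ is complete if and only if its coupling matrix intertwines the modular matrices of the two chiral representation categories \cite{KL04,Mug10,BKL15}. This is a theorem on modular tensor categories. It becomes a statement about $Z(\tau)$ once the chiral characters are known to be modular, and it says nothing about irrational theories. Benedetti, Casini, Kawahigashi, Longo and Mag\'an \cite{BCKLM24} argued for the general equivalence using the replica trick; see \cite{BDT26} for the Ising model. Their argument starts from the Euclidean correlators of twist fields, which the axioms of a net do not provide. For \emph{chiral} nets, Henriques and Tener recently constructed the genus zero Euclidean theory and proved that the vacuum character converges \cite{HT26}, and Xu related the global index to mutual information \cite{Xu26}. To our knowledge, neither implication of Rehren's proposal has been proved for general two-dimensional nets.

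Our nets are defined in section \ref{s1}. Apart from the usual axioms, we assume only that $e^{-\beta H}$ is of trace class for $\beta>0$, where $H=L_0+\bar L_0$.

\begin{thm}[Modular invariance and completeness]\label{main}
For a two-dimensional conformal net $\B$, the following are equivalent.

(a) $\B$ is complete.

(b) $Z(-1/\tau)=Z(\tau)$ for all $\tau$ in the upper half-plane.

(c) $\displaystyle\lim_{\beta\to0}e^{-\pi^2(c+\bar c)/6\beta}\,\Tr e^{-\beta H}=1$.
\end{thm}

The failure of completeness can also be measured. Let $M$ be the algebra generated by two strictly spacelike double cones, and let $\wh M\supset M$ be the commutant of the algebra of their complement.

\begin{thm}[Cardy formula]\label{cardy}
For every two-dimensional conformal net there is $\lambda\in[1,\infty]$ such that
\begin{align*}
\lim_{\beta\to0}e^{-\pi^2(c+\bar c)/6\beta}\,\Tr e^{-\beta H}=\lambda^{-1}.
\end{align*}
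We have $\lambda=1$ if and only if $M=\wh M$. If $\lambda<\infty$, then $\lambda^2$ is the index of a conditional expectation $\wh M\to M$.
\end{thm}

We now explain the proof. Its main idea comes from Gui's Bisognano-Wichmann (B-W) theorem for categorical extensions \cite{Gui21}. There a charged sector is treated as an off-diagonal corner of a matrix of von Neumann algebras. The modular operator of this corner is a Connes spatial derivative, and it acts geometrically. Its normalization is fixed by the symmetry between an interval and its complement. We apply this idea to the twisted sector of $\B\otimes\B$, which need not be dualizable. That sector is the vacuum Hilbert space of $\B$, regarded as a module over two double cones and over their complement.

The B-W theorem allows us to turn a twist field into an off-diagonal element $a$ of a non-commutative $L^4$-space. One should picture $a$ as a Euclidean rectangle. The products $a^*a$ and $aa^*$ are the two cylinders obtained by gluing the rectangle to its mirror image along one or the other pair of opposite sides. When $\B$ is complete, their squared norms are, up to a universal factor, the values of $Z$ at $\tau$ and at $-1/\tau$. \emph{Modular invariance is then the identity $\|a^*a\|_2=\|aa^*\|_2$.} When $\B$ is not complete, one of the two products lives in $L^2(\wh M)$ instead of $L^2(M)$. An ergodic theorem detects the difference at high temperature.

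Some comments on the results and on earlier ideas:
\begin{itemize}
\item The trace class condition is needed to define $Z$. It is not automatic in two dimensions, where even the split property can fail \cite{MTW18}. We do not treat surfaces of higher genus.
\item The chiral subnets of $\B$ play no role beyond their Virasoro algebras. For example, consider the net of a full rank even lattice in $\mathbb R^{p,q}$ \cite{AGT25}, which is in general irrational. By Poisson summation and theorem \ref{main}, it is complete exactly when the lattice is unimodular.
\item That four twist fields compute a torus partition function is well known in physics \cite{DFMS87,Hea10}. Twisted sectors of nets were constructed in \cite{LX04}. For chiral nets, the geometric modular flow of product states and its relation to the index appear in \cite{KL05,LMR10}, following \cite{Lon97}. The use of $\Delta^{1/4}$ to reach $e^{-\beta L_0}$ goes back to \cite{BDL07}.
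\item We rely on the representations of the semigroup of annuli constructed in \cite{Ner90,HT24,HT25a}. Moving local operators through thin annuli is a technique of \cite{HT25b}.
\end{itemize}

The article is arranged as follows. Section \ref{s1} collects the background. In section \ref{s2} we express the partition function as a norm of a state on two double cones. In section \ref{s3} we prove the B-W theorem for twist fields. Sections \ref{s4} and \ref{s5} prove the two directions of theorem \ref{main}, together with theorem \ref{cardy} and the applications. Two general lemmas of modular theory are proved in sections \ref{sA} and \ref{sB}.

\section{Backgrounds}\label{s1}

Inner products are antilinear in the first variable. Let $\mathfrak E=\mathbb R^2/(2\pi,-2\pi)\mathbb Z$ be the cylinder with lightlike coordinates $(u,v)$. A \textbf{double cone} is a set $\Oc=(a_1,b_1)\times(a_2,b_2)$ whose sides are shorter than $2\pi$. Its spacelike complement is $\Oc'=(b_1,a_1+2\pi)\times(b_2-2\pi,a_2)$. Two double cones are \textbf{strictly spacelike} if the closure of one lies in the complement of the other. The complement of their union then consists of two double cones.

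Let $\G$ be the universal cover of $\mathrm{Diff}^+(S^1)$, acting on $\mathbb R$. The group $\G\times\G$ acts on $\mathfrak E$. It is transitive on pairs of strictly spacelike double cones.

\begin{df}
A \textbf{two-dimensional conformal net} $\B$ is an isotone family of von Neumann algebras $\B(\Oc)$ on a separable Hilbert space $\Hi$ with the following properties.\\
(a) (Locality) $\B(\Oc')\subset\B(\Oc)'$.\\
(b) (Virasoro symmetry) $\Hi$ carries commuting unitary positive energy Virasoro representations $L_n,\bar L_n$ with central charges $c,\bar c$, and $e^{2\pi i(L_0-\bar L_0)}=1$. They integrate to a projective representation $U$ of $\G\times\G$.\\
(c) (Covariance) $U(\gamma)\B(\Oc)U(\gamma)^*=\B(\gamma\Oc)$. If $\gamma$ fixes $\Oc$ pointwise, then $U(\gamma)\in\B(\Oc)'$.\\
(d) (Vacuum) The kernel of $H=L_0+\bar L_0$ is spanned by a unit vector $\Omega$, which is cyclic for the net.\\
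(e) (Trace class condition) $\Tr e^{-\beta H}<\infty$ for all $\beta>0$.

We call $\B$ \textbf{complete} if $(\B(\Oc_1)\vee\B(\Oc_3))'=\B(\Oc_0)\vee\B(\Oc_2)$ whenever $\Oc_0,\Oc_2$ are strictly spacelike and the complement of their union is $\Oc_1\cup\Oc_3$.
\end{df}

By covariance, completeness can be tested on one configuration. We write $\omega=\bk{\Omega,\cdot\,\Omega}$ and
\begin{align*}
\Zc(\beta_L,\beta_R)=\Tr e^{-\beta_L(L_0-c/24)-\beta_R(\bar L_0-\bar c/24)}.
\end{align*}
This function is holomorphic for $\operatorname{Re}\beta_L,\operatorname{Re}\beta_R>0$, and $Z(\tau)=\Zc(-2\pi i\tau,2\pi i\bar\tau)$.

We shall use the following standard facts \cite{BGL93}, \cite[Sec.~2]{KL04}. Each $\B(\Oc)$ is a factor with cyclic separating vector $\Omega$. It is generated by the algebras of the double cones compactly contained in $\Oc$, and $\B(\Oc)'=\B(\Oc')$. For $O=(-\frac\pi2,\frac\pi2)^2$, the modular operator of $(\B(O),\Omega)$ is
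\begin{align}
\Delta_O=e^{-2\pi(K_L+K_R)},\qquad K_L=\tfrac12(L_1+L_{-1}),\quad K_R=\tfrac12(\bar L_1+\bar L_{-1}).\label{bw}
\end{align}

On each chiral circle we use the coordinates $w=e^{iu}$ and $X=(w+i)/(1+iw)$. The map $w\mapsto X$ sends the closed unit disc $\Db$ to the upper half-plane. It sends the right half-disc to the first quadrant and the arc $|u|<\pi/2$ to $(0,\infty)$. For $z\in\mathbb C$ let $\delta_z$ be the M\"obius map $X\mapsto e^zX$. For real $t$, $e^{itK_L}$ implements $\delta_t$. We put
\begin{align*}
\rho=\delta_{i\pi/2},\qquad\text{that is,}\qquad\rho(w)=(w-1)/(w+1).
\end{align*}

Next we recall annuli. An \textbf{annulus} is the region between two smoothly parametrized Jordan curves, one incoming and one outgoing, up to conformal equivalence. The curves may touch. If they do not, the annulus is \textbf{thick}. Annuli are composed by welding, and $A^\dagger$ denotes the mirror image of $A$. A diffeomorphism $\gamma$ is the annulus with incoming curve $\gamma$ and outgoing curve the identity. A \textbf{univalent map} is a smooth embedding $f:\Db\to\Db$ that is holomorphic in the interior. We identify it with the annulus whose incoming curve is $f|_{S^1}$ and whose outgoing curve is the identity.

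\begin{thm}[{\cite{Ner90}, \cite[Secs.~5--7]{HT25a}, \cite[Sec.~4]{HT25b}}]\label{ann}
On a direct sum of irreducible unitary positive energy Virasoro modules with central charge $c$, the projective representation $U$ of $\G$ extends to a holomorphic representation, by bounded operators in $U(\G)''$, of a central extension of the semigroup of annuli by $\mathbb C^\times\times\mathbb Z$. Thus an annulus has \textbf{representatives}, which are unique up to non-zero scalars and powers of the central element $e^{2\pi iL_0}$. They have the following properties.

(A1) Products and adjoints of representatives represent $A_1A_2$ and $A^\dagger$. For $0<r<1$, the operator $r^{L_0}$ represents the map $w\mapsto rw$.

(A2) If $\Omega$ is killed by all $L_n$ with $n\ge-1$, then a representative of a univalent map sends $\Omega$ to a non-zero multiple of $\Omega$.

(A3) Suppose that the two boundary parametrizations of $A$ agree on a neighborhood of a closed arc. Then $A$ has a representative in the von Neumann algebra generated by those $U(\gamma)$ for which $\gamma$ fixes pointwise the preimage of that arc in $\mathbb R$.
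\end{thm}

By uniformization, every thick annulus has a representative $U(\gamma_1)r^{L_0}U(\gamma_2)$. In particular its representatives have dense range.

For a pair $\mathbf f=(f_L,f_R)$ of univalent maps, $\Pi(\mathbf f)$ denotes the product of a representative of $f_L$ for the $L_n$ and a representative of $f_R$ for the $\bar L_n$. It is normalized so that $\Pi(\mathbf f)\Omega=\Omega$.

\begin{lm}\label{univ}
(a) Let $\Oc=I_L\times I_R$ and $\gamma=(\gamma_L,\gamma_R)\in\G\times\G$. Suppose that $f_L(e^{iu})=e^{i\gamma_L(u)}$ near $\overline{I_L}$ and $f_R(e^{iv})=e^{i\gamma_R(v)}$ near $\overline{I_R}$. Then $\Pi(\mathbf f)$ can be chosen so that
\begin{align*}
\Pi(\mathbf f)x\Omega=U(\gamma)xU(\gamma)^*\Omega\qquad(x\in\B(\Oc)).
\end{align*}
(b) Let $f$ be univalent with $f(\Db)\subset\{\operatorname{Re}w>0\}$. For each choice of $\Pi(f,f)$ there is a choice of $\Pi(\rho f,\rho f)$ with $\Delta_O^{1/4}\Pi(f,f)=\Pi(\rho f,\rho f)$.
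\end{lm}

\begin{proof}
(a) Apply (A3) to the annuli $f_L\gamma_L^{-1}$ and $f_R\gamma_R^{-1}$. By covariance we may take $\Pi(\mathbf f)=YU(\gamma)$ with $Y\in\B(\gamma\Oc)'$. Then $\Pi(\mathbf f)x=U(\gamma)xU(\gamma)^*\Pi(\mathbf f)$, and we apply this to $\Omega$.

(b) Fix $r<1$ and put $f_r(w)=f(rw)$. In the coordinate $X$, the set $f_r(\Db)$ is compact in the open first quadrant. So $\delta_zf_r$ is a holomorphic family of thick annuli on an open strip containing $0\le\operatorname{Im}z\le\pi/2$. Lift it to the central extension, starting from $\Pi(f,f)r^H$ at $z=0$, and normalize the lift to fix $\Omega$. This gives a holomorphic extension of $t\mapsto e^{it(K_L+K_R)}\Pi(f,f)r^H$ to the strip. Evaluating at $z=i\pi/2$ gives
\begin{align*}
\Delta_O^{1/4}\Pi(f,f)r^H=\Pi(\rho f,\rho f)r^H.
\end{align*}
The claim follows because $r^H$ has dense range, both $\Pi$'s are bounded, and $\Delta_O^{1/4}$ is closed.
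\end{proof}

Finally, let $\chi$ be a normal semifinite faithful (n.s.f.) weight on a von Neumann algebra $\Pc$. Write $\Lambda:\mathfrak n_\chi\to L^2(\Pc)$ for its GNS map and $\Delta_\chi$ for its modular operator. For a normal positive functional $\nu$ we set
\begin{align*}
Q(\nu|\chi)=\sup\big\{|\nu(x)|^2:\ x\in\mathfrak n_\chi\cap\mathfrak n_\chi^*,\ \|\Delta_\chi^{1/4}\Lambda(x)\|\le1\big\}.
\end{align*}
Thus $Q(\nu|\chi)$ is finite exactly when $\nu(x)=\bk{v,\Delta_\chi^{1/4}\Lambda(x)}$ for some $v\in L^2(\Pc)$, and then it equals $\|v\|^2$. It does not change if $\nu$ is composed with $\sigma_t^\chi$. For states, $\log Q$ is the sandwiched R\'enyi divergence of order two \cite{AM82,BST18}. We write $\omega_\eta=\bk{\eta,\cdot\,\eta}$, restricted to the algebra on which the second argument of $Q$ is defined.

\section{Twist fields and the torus partition function}\label{s2}

The map $(u,v)\mapsto(2u,2v)$ is a double covering of $\mathfrak E$ by itself. For $g\in\G$ put $g^{(2)}(u)=g(2u)/2$, and similarly for pairs. Let $\Oc$ be a double cone and let $\widetilde\Oc$ be a component of its preimage. The inverse branch $\Oc\to\widetilde\Oc$ extends to an element of $\G\times\G$. By covariance, it induces an isomorphism $\sigma_{\widetilde\Oc}:\B(\Oc)\to\B(\widetilde\Oc)$ that is independent of the extension. These isomorphisms are compatible with inclusions, and
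\begin{align}
\Ad U(g^{(2)})\circ\sigma_{\widetilde\Oc}=\sigma_{g^{(2)}\widetilde\Oc}\circ\Ad U(g)\qquad(g\in\G\times\G).\label{equiv}
\end{align}
They make $\Hi$ the twisted sector of $\B\otimes\B$. Put
\begin{align*}
O_k=\big(-\tfrac\pi4,\tfrac\pi4\big)^2+\big(\tfrac{k\pi}2,-\tfrac{k\pi}2\big),\qquad\sigma_k=\sigma_{O_k}\qquad(k\in\mathbb Z/4).
\end{align*}
Then $O_0,O_2$ lie over $O$, and $O_1,O_3$ lie over $O'$. We define
\begin{align*}
M=\B(O_0)\vee\B(O_2),\qquad N=\B(O_1)\vee\B(O_3),\qquad\wh M=N'.
\end{align*}
So $\B$ is complete if and only if $M=\wh M$. The rotation $R=e^{i\pi(L_0-\bar L_0)/2}$ fixes $\Omega$ and exchanges $M$ and $N$.

The operators $L_{\pm2}/2$ and $L_0/2+c/16$ span a copy of $\mathfrak{sl}_2$, and so do their barred versions. They integrate to a positive energy unitary representation $U^{(2)}$ of two copies of the universal cover of the M\"obius group. Up to a phase, $U^{(2)}(g)=U(g^{(2)})$. The vector $\Omega$ has lowest weights $c/16$ and $\bar c/16$. The dilation generators are
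\begin{align*}
K_L^{(2)}=\tfrac14(L_2+L_{-2}),\qquad K_R^{(2)}=\tfrac14(\bar L_2+\bar L_{-2}),
\end{align*}
and $\Ad R$ reverses the sign of both.

For $\bt=(\theta_L,\theta_R)\in(0,\frac\pi2)^2$ we define the \textbf{twist vector}
\begin{align*}
\eta_\bt=e^{-\theta_LK_L^{(2)}-\theta_RK_R^{(2)}}\Omega.
\end{align*}
We write $\theta'=\frac\pi2-\theta$ and $\bt'=(\theta_L',\theta_R')$. For an $\mathfrak{sl}_2$ lowest weight vector $\xi$ of weight $h$ one has
\begin{align*}
e^{-\theta(L_1+L_{-1})/2}\xi=\cos(\theta/2)^{-2h}e^{-tL_{-1}}\xi,\qquad t=\tan(\theta/2).
\end{align*}
This is the coherent vector of the point $w=-t$, that is, of $X=ie^{i\theta}$. With $g_\theta(w)=(w-t)/(1-tw)$ we therefore have
\begin{align}
\eta_\bt\in\mathbb C\,U^{(2)}(g_{\theta_L},g_{\theta_R})\Omega,\qquad\|\eta_\bt\|^2=(\cos\theta_L)^{-c/8}(\cos\theta_R)^{-\bar c/8}.\label{coh}
\end{align}

We now describe the surface attached to a twist vector. The rational map $p_\theta(z)=g_\theta(z^2)$ is branched over $-t$ and $-1/t$. Let $D_+$ and $D_-$ be the closed right and left half-planes in the Riemann sphere. Over $D_+$ the map $p_\theta$ has two inverse branches
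\begin{align*}
s_\theta^\pm(w)=\pm\sqrt{g_\theta^{-1}(w)}.
\end{align*}
They have disjoint images and commute with the reflection $j(z)=1/\bar z$. Let $\Ab_\theta=p_\theta^{-1}(D_-)$. This is a thick annulus, with incoming curve $s^+_\theta\rho^{-1}|_{S^1}$ and outgoing curve $js^-_\theta\rho^{-1}|_{S^1}$. Define $\beta(\theta)$ by $\Ab_\theta\simeq\{e^{-\beta(\theta)/2}\le|z|\le1\}$.

\begin{lm}\label{modulus}
The function $\beta$ is an increasing bijection $(0,\frac\pi2)\to(0,\infty)$, and $\beta(\theta)\beta(\theta')=4\pi^2$.
\end{lm}

\begin{proof}
The preimage of the left half-disc under $p_\theta$ is a Jordan domain with four corners, which lie over $\pm i$. Map it conformally onto a Euclidean rectangle. Let $\ell_1$ be the length of the two sides over the diameter, and $\ell_2$ that of the two sides over the arc. Now $\Ab_\theta$ is this rectangle glued to its mirror image along the latter sides. It is a flat cylinder of circumference $2\ell_1$ and height $\ell_2$, so $\beta(\theta)=2\pi\ell_2/\ell_1$.

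In the coordinate $X$, the left half-disc is the second quadrant and the branch point is $ie^{i\theta}$. Reflection in the bisector of the quadrant exchanges its two sides and replaces $\theta$ by $\theta'$. Hence $\beta(\theta')=2\pi\ell_1/\ell_2$.

Finally, $\Ab_\theta$ consists of two copies of $D_-\setminus[-1/t,-t]$ glued along the slit. Its modulus therefore increases continuously to $\infty$ as $t\to1$. The product formula gives $\beta\to0$ at the other end.
\end{proof}

\begin{pp}\label{two}
There is a product $Y_\bt$ of a representative of $\Ab_{\theta_L}$ for the $L_n$ and a representative of $\Ab_{\theta_R}$ for the $\bar L_n$ such that, for all $x,y\in\B(O)$,
\begin{align}
\bk{\eta_\bt,\sigma_2(y)\sigma_0(x)\eta_\bt}=\bk{\Delta_O^{1/4}y^*\Omega,\,Y_\bt\Delta_O^{1/4}x\Omega}.\label{twoeq}
\end{align}
\end{pp}

\begin{proof}
Fix $0<b<\pi/2$, and assume first that $x,y\in\B((-b,b)^2)$. By the Riemann mapping theorem there is a univalent $f$ with $f(\Db)\subset\{\operatorname{Re}w>0\}$ such that $f(S^1)$ contains a neighborhood in $S^1$ of the arc $|u|\le b$. Choose $\gamma\in\G$ that agrees with $f$ near the preimage of this arc. Put $\tilde x=U(\gamma,\gamma)^*xU(\gamma,\gamma)$, and define $\tilde y$ likewise. By lemma \ref{univ}, with $F=\Pi(\rho f,\rho f)$,
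\begin{align}
\Delta_O^{1/4}x\Omega=F\tilde x\Omega,\qquad\Delta_O^{1/4}y^*\Omega=F\tilde y^*\Omega.\label{F}
\end{align}

Let $W=U^{(2)}(g_{\theta_L},g_{\theta_R})$. The maps $\Ad W^*\circ\sigma_0$ and $\Ad W^*\circ\sigma_2$ are induced by lifts of $(s^+_{\theta_L},s^+_{\theta_R})$ and of $(s^-_{\theta_L},s^-_{\theta_R})$ respectively. Put $F_\pm=\Pi(s^\pm_{\theta_L}f,s^\pm_{\theta_R}f)$, chosen as in lemma \ref{univ}(a). By that lemma and \eqref{coh}, the left side of \eqref{twoeq} equals
\begin{align*}
\|\eta_\bt\|^2\bk{W^*\sigma_2(y^*)W\Omega,W^*\sigma_0(x)W\Omega}=\|\eta_\bt\|^2\bk{\tilde y^*\Omega,F_-^*F_+\tilde x\Omega}.
\end{align*}

In each chirality, the annulus $(s^-f)^\dagger(s^+f)$ is the sphere with the discs $s^+f(\Db)$ and $js^-f(\Db)$ removed. These discs lie in $s^+(D_+)$ and $s^-(D_+)$ respectively. Cutting along the boundaries of the two larger discs gives
\begin{align*}
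(s^-_\theta f)^\dagger(s^+_\theta f)=(\rho f)^\dagger\,\Ab_\theta\,(\rho f).
\end{align*}
By (A1), $\|\eta_\bt\|^2F_-^*F_+=F^*Y_\bt F$ for suitable representatives. Together with \eqref{F}, this proves \eqref{twoeq} on $\B((-b,b)^2)$.

Since $\rho f$ is thick, $F$ has dense range. So the vectors in \eqref{F} form dense sets, and $Y_\bt$ does not depend on $b$. Both sides of \eqref{twoeq} are separately $\sigma$-weakly continuous in $x$ and $y$. Letting $b\to\pi/2$ finishes the proof.
\end{proof}

By the definition of $\beta$, for some scalar $\kappa$ and some $\gamma_1,\gamma_2\in\G\times\G$ we have
\begin{align}
Y_\bt=\kappa\,U(\gamma_1)e^{-(\beta(\theta_L)L_0+\beta(\theta_R)\bar L_0)/2}U(\gamma_2).\label{Y}
\end{align}
In particular, $Y_\bt$ is Hilbert-Schmidt.

\begin{co}\label{split}
The map $x\otimes y\mapsto\sigma_0(x)\sigma_2(y)$ extends to an isomorphism $\B(O)\bar\otimes\B(O)\to M$. If $\psi$ is the state on $M$ corresponding to $\omega\otimes\omega$, then
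\begin{align*}
q(\bt):=Q(\omega_{\eta_\bt}|\psi)=\Tr(Y_\bt^*Y_\bt)<\infty.
\end{align*}
\end{co}

\begin{proof}
Let $J_O$ be the modular conjugation, so that $\Delta_O^{1/4}y^*\Omega=J_O\Delta_O^{1/4}y\Omega$. There is $v\in\Hi\otimes\Hi$ with $\bk{v,\xi\otimes\xi'}=\bk{J_O\xi',Y_\bt\xi}$ and $\|v\|^2=\Tr(Y_\bt^*Y_\bt)$. The right side of \eqref{twoeq} is the value at $x\otimes y$ of the normal functional
\begin{align*}
T\mapsto\bk{v,(\Delta_O\otimes\Delta_O)^{1/4}T(\Omega\otimes\Omega)}.
\end{align*}
By \eqref{twoeq} this functional is positive. By \eqref{coh} and the Reeh-Schlieder property, $\eta_\bt$ is cyclic for $M$. Hence the GNS representation of the functional is a normal extension of $x\otimes y\mapsto\sigma_0(x)\sigma_2(y)$. It is injective because $\B(O)\bar\otimes\B(O)$ is a factor. The formula for $Q$ now follows from its definition.
\end{proof}

The scalar $\kappa$ is the conformal anomaly. We need only know that it is universal. For this we compare with the net
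\begin{align*}
\B_8(I\times J)=\mathcal A_{E_8}(I)\otimes\mathcal A_{E_8}(J),
\end{align*}
where $\mathcal A_{E_8}$ is the $E_8$ lattice net. It has $c=\bar c=8$, and it is complete because $\mathcal A_{E_8}$ has $\mu$-index one \cite{DX06}. Its partition function is a product of two copies of the character $E_4/\eta^8$, which is invariant under $\tau\mapsto-1/\tau$.

\begin{pp}\label{torus}
There is a real function $G$ on $(0,\frac\pi2)$, independent of $\B$, such that
\begin{align*}
q(\bt)=e^{cG(\theta_L)+\bar cG(\theta_R)}\,\Zc(\beta(\theta_L),\beta(\theta_R)).
\end{align*}
\end{pp}

\begin{proof}
Factor $\Ab_\theta$ as a round annulus between two diffeomorphisms $\gamma_1,\gamma_2$. For any unitary central charge $c$, define in the Virasoro vacuum module
\begin{align*}
n_c(\theta)=|\bk{\Omega,U(\gamma_1)e^{-\beta(\theta)L_0/2}U(\gamma_2)\Omega}|\le1.
\end{align*}
Putting $x=y=1$ in \eqref{twoeq} and using \eqref{Y} gives
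\begin{align*}
\|\eta_\bt\|^2=|\kappa|\,n_c(\theta_L)n_{\bar c}(\theta_R).
\end{align*}
For $\B_8$ this shows that $n_8>0$.

In a tensor product of two vacuum modules, $\Omega\otimes\Omega$ generates the vacuum module for the sum of the central charges. So $n_{c_1+c_2}=n_{c_1}n_{c_2}$. Every number $\ge1$ is a unitary central charge. For positive integers $k,m$ we therefore get $n_c^k\ge n_8^m$ if $8m\ge kc+1$, and $n_c^k\le n_8^m$ if $kc\ge8m+1$. Letting $k\to\infty$ gives $n_c=n_8^{c/8}$.

The formula now follows from \eqref{coh}, \eqref{Y} and corollary \ref{split}, with
\begin{equation*}
G(\theta)=-\tfrac14\log\cos\theta-\tfrac14\log n_8(\theta)-\beta(\theta)/24.\qedhere
\end{equation*}
\end{proof}

\section{Bisognano-Wichmann theorem for twist fields}\label{s3}

Let $\varphi=\psi\circ\Ad R$, a state on the factor $N$. By \eqref{equiv}, it corresponds to $\omega\otimes\omega$ under $\sigma_1\otimes\sigma_3$, and $\varphi\circ\Ad R=\psi$.

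We recall spatial derivatives from \cite{Con80} and \cite[Sec.~IX.3]{Tak03}. Let $\Omega_\varphi\in L^2(N)$ be the GNS vector. A vector $\zeta\in\Hi$ is \textbf{bounded} if $y\Omega_\varphi\mapsto y\zeta$ $(y\in N)$ extends to a bounded operator $\Phi(\zeta):L^2(N)\to\Hi$. These operators are the bounded twist fields. For an n.s.f.\ weight $\chi$ on $\wh M$, the spatial derivative satisfies
\begin{align}
\chi(\Phi(\zeta)\Phi(\zeta)^*)=\|(d\chi/d\varphi)^{1/2}\zeta\|^2,\label{spatial}
\end{align}
where the right side is $\infty$ outside the domain. Its imaginary powers implement $\sigma^\chi_t$ on $\wh M$ and $\sigma^\varphi_{-t}$ on $N$. Conversely, every non-singular positive operator whose imaginary powers implement $\sigma_{-t}^\varphi$ on $N$ is $d\chi/d\varphi$ for a unique n.s.f.\ weight $\chi$. Define
\begin{align*}
\Delta=e^{-2\pi(K_L^{(2)}+K_R^{(2)})}.
\end{align*}

\begin{thm}\label{BW}
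There is a unique n.s.f.\ weight $\wh\psi$ on $\wh M$ with $d\wh\psi/d\varphi=\Delta$. Put $\lambda=\wh\psi(1)$.

(a) If $\lambda<\infty$, there is a conditional expectation $E:\wh M\to M$ with $\wh\psi=\lambda\,\psi\circ E$ and $\operatorname{Ind}E=\lambda^2$.

(b) We have $\lambda\ge1$. Equality holds if and only if $\B$ is complete, and then $\wh\psi=\psi$.
\end{thm}

\begin{proof}
By \eqref{bw} and \eqref{equiv}, $\Ad\Delta^{it}$ restricts to $\sigma_t^\psi$ on $M$. Since $R\Delta R^*=\Delta^{-1}$, it restricts to $\sigma_{-t}^\varphi$ on $N$. This gives $\wh\psi$, and $\sigma_t^{\wh\psi}=\Ad\Delta^{it}$.

(a) The modular group of $\wh\psi$ preserves the factor $M$ and restricts to that of $\psi$. So $\wh\psi|_M=\lambda\psi$, and Takesaki's theorem gives $E$.

We now use the symmetry between $M$ and $N$. Let $\wh\varphi=\wh\psi\circ\Ad R^*$, a functional on $M'$. Conjugating $d\wh\psi/d\varphi=\Delta$ by $R$ gives $d\wh\varphi/d\psi=\Delta^{-1}$. Hence $d\psi/d\wh\varphi=\Delta$. Kosaki's dual operator valued weight $E^{-1}:M'\to N$ \cite{Kos86} is characterized by
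\begin{align*}
\frac{d\psi}{d(\varphi\circ E^{-1})}=\frac{d(\psi\circ E)}{d\varphi}.
\end{align*}
The right side is $\lambda^{-1}\Delta$, so $\varphi\circ E^{-1}=\lambda\wh\varphi$. Evaluating at $1$ gives $\operatorname{Ind}E=E^{-1}(1)=\lambda^2$.

(b) The index is at least one, with equality exactly when $M=\wh M$. If $M=\wh M$, then $\wh\psi$ and $\psi$ have the same modular group on a factor. They are therefore proportional, so $\lambda<\infty$ and (a) applies.
\end{proof}

Let $T_s$ be the image under $U^{(2)}$ of the translation $X\mapsto X+s$, taken in both chiralities. Its generator is positive, and
\begin{align}
\Delta^{it}T_s\Delta^{-it}=T_{e^{-2\pi t}s}.\label{axb}
\end{align}

\begin{pp}\label{transl}
For $s\ge0$, the map $\alpha_s=\Ad T_s$ sends $M$ into $M$ and $\wh M$ into $\wh M$. We have $\psi\circ\alpha_s=\psi$. If $x\in\wh M_+$ and $\wh\psi(x)<\infty$, then $\wh\psi(\alpha_s(x))=\wh\psi(x)$. Moreover, $\bigcap_{s\ge0}\alpha_s(\wh M)=\mathbb C$.
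\end{pp}

\begin{proof}
For $s\ge0$ the translation shrinks $O$ and enlarges $O'$. The inclusions and the invariance of $\psi$ follow from \eqref{equiv}. As $s\to\infty$, the images of $O_1$ and $O_3$ increase to
\begin{align*}
\Oc=\big(\tfrac\pi4,\tfrac{5\pi}4\big)\times\big(-\tfrac{3\pi}4,\tfrac\pi4\big)
\end{align*}
and to $\Oc'$ respectively. Hence $\bigcap_s\alpha_s(\wh M)=(\B(\Oc)\vee\B(\Oc'))'=\mathbb C$.

It remains to treat $\wh\psi$. Identify $L^2(N)$ with $\Hi\otimes\Hi$, and let $W_s$ be the ordinary M\"obius translation on both tensor factors. It fixes $\Omega_\varphi$. By \eqref{equiv}, for $y\in N$ and $s\geq 0$ the element $T_s^*yT_s\in N$ acts on $L^2(N)$ as $W_s^*yW_s$. So for bounded $\zeta$, the operator $T_s\Phi(\zeta)W_s^*$ intertwines the actions of $N$. It must then be $\Phi(T_s\zeta)$, and
\begin{align*}
\alpha_s(\Phi(\zeta)\Phi(\zeta)^*)=\Phi(T_s\zeta)\Phi(T_s\zeta)^*.
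\end{align*}

Since $T_s$ has positive generator, the right side of \eqref{axb} extends boundedly and holomorphically to $-\frac12\le\operatorname{Im}t\le0$. Hence $\Delta^{1/2}T_s\supset T_{-s}\Delta^{1/2}$. By \eqref{spatial}, $\alpha_s$ preserves the value of $\wh\psi$ on $\Phi(\zeta)\Phi(\zeta)^*$ whenever that value is finite.

Finally, choose bounded vectors $\zeta_i$ with $\sum_i\Phi(\zeta_i)\Phi(\zeta_i)^*=1$. Every $x\in\wh M_+$ equals $\sum_i\Phi(x^{1/2}\zeta_i)\Phi(x^{1/2}\zeta_i)^*$, and normality gives the claim.
\end{proof}

\section{Completeness implies modular invariance}\label{s4}

The following identity is the crossing symmetry of four twist fields. It holds whether or not $\B$ is complete.

\begin{thm}\label{cross}
For all $\bt\in(0,\frac\pi2)^2$ we have $q(\bt')=Q(\omega_{\eta_\bt}|\wh\psi)$.
\end{thm}

\begin{proof}
Let $\eta=R\eta_{\bt'}=e^{\theta_L'K_L^{(2)}+\theta_R'K_R^{(2)}}\Omega$. By corollary \ref{split} and the definition of $\varphi$, we have $Q(\omega_\eta|\varphi)=q(\bt')<\infty$. By the joint spectral calculus of $K_L^{(2)}$ and $K_R^{(2)}$, the vector $\eta$ is in the domain of $\Delta^{1/4}$, and $\Delta^{1/4}\eta=\eta_\bt$. Since $\Delta=d\wh\psi/d\varphi$ by theorem \ref{BW}, the claim follows from lemma \ref{L4}.
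\end{proof}

\begin{co}\label{ratio}
For every $\B$, writing $\beta_L=\beta(\theta_L)$ and $\beta_R=\beta(\theta_R)$,
\begin{align}
\frac{\Zc(4\pi^2/\beta_L,4\pi^2/\beta_R)}{\Zc(\beta_L,\beta_R)}=\frac{Q(\omega_{\eta_\bt}|\wh\psi)}{Q(\omega_{\eta_\bt}|\psi)}.\label{ratioeq}
\end{align}
\end{co}

\begin{proof}
The right side is $q(\bt')/q(\bt)$. By lemma \ref{modulus} and proposition \ref{torus}, it equals the left side multiplied by
\begin{align*}
\exp\big(c(G(\theta_L')-G(\theta_L))+\bar c(G(\theta_R')-G(\theta_R))\big).
\end{align*}
For $\B_8$ the left side of \eqref{ratioeq} is $1$, and so is the right side by theorem \ref{BW}(b). Taking $\theta_L=\theta_R$ gives $G(\theta')=G(\theta)$. Since $G$ does not depend on the net, the extra factor is always $1$.
\end{proof}

\begin{proof}[Proof of (a)$\Rightarrow$(b) in theorem \ref{main}]
If $\B$ is complete, then $\wh\psi=\psi$. By corollary \ref{ratio} and lemma \ref{modulus},
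\begin{align*}
\Zc(4\pi^2/\beta_L,4\pi^2/\beta_R)=\Zc(\beta_L,\beta_R)
\end{align*}
for all $\beta_L,\beta_R>0$. Both sides are holomorphic on the product of two right half-planes, so they agree there. Now put $\beta_L=-2\pi i\tau$ and $\beta_R=2\pi i\bar\tau$.
\end{proof}

\section{Modular invariance implies completeness}\label{s5}

\begin{proof}[Proof of theorem \ref{cardy}]
Let $\lambda$ be as in theorem \ref{BW}. Only the value of the limit remains to be computed.

For $\zeta$ in the upper half-plane, let $\nu_\zeta$ be the state of the vector $U^{(2)}(g,g)\Omega$. Here $g$ is any element of the covering group with $g(i)=\zeta$ in the coordinate $X$. This state is well defined because rotations change $\Omega$ only by a phase. By \eqref{coh}, the normalization of $\omega_{\eta_{(\theta,\theta)}}$ is $\nu_\zeta$ with $\zeta=ie^{i\theta}$. We also have
\begin{align*}
\nu_\zeta\circ\alpha_s=\nu_{\zeta-s},\qquad\nu_\zeta\circ\Ad\Delta^{it}=\nu_{e^{2\pi t}\zeta}.
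\end{align*}
The second relation shows that $Q(\nu_\zeta|\psi)$ and $Q(\nu_\zeta|\wh\psi)$ depend only on $\arg\zeta$.

Fix $\zeta_0=e^{3\pi i/4}$. Both quantities are finite at $\zeta_0$, by corollary \ref{split} and theorem \ref{cross}. By \eqref{axb} and proposition \ref{transl}, lemma \ref{erg} applies to $(M,\psi)$ and to $(\wh M,\wh\psi)$. As $s\to\infty$ it gives
\begin{align*}
Q(\nu_{\zeta_0-s}|\psi)\to1,\qquad Q(\nu_{\zeta_0-s}|\wh\psi)\to\lambda^{-1}.
\end{align*}
Meanwhile $\arg(\zeta_0-s)$ increases continuously to $\pi$. The right side of \eqref{ratioeq} does not change when $\eta_\bt$ is normalized. It therefore tends to $\lambda^{-1}$ as $\theta_L=\theta_R\to\pi/2$. By lemma \ref{modulus},
\begin{align}
\lim_{\beta\to0}\frac{\Zc(\beta,\beta)}{\Zc(4\pi^2/\beta,4\pi^2/\beta)}=\lambda^{-1}.\label{lim}
\end{align}
As $\beta\to0$, the numerator is asymptotic to $\Tr e^{-\beta H}$. Since $\ker H=\mathbb C\Omega$, the denominator is asymptotic to $e^{\pi^2(c+\bar c)/6\beta}$. This proves the theorem.
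\end{proof}

\begin{proof}[End of the proof of theorem \ref{main}]
By theorem \ref{cardy}, each of (a) and (c) is equivalent to $\lambda=1$. We have shown that (a) implies (b). If (b) holds, then the ratio in \eqref{lim} is identically $1$, so $\lambda=1$.
\end{proof}

\begin{co}
Suppose that $\B$ satisfies the equivalent conditions of theorem \ref{main}.

(a) We have $c-\bar c\in8\mathbb Z$. The function $Z$ is invariant under all of $\mathrm{SL}(2,\mathbb Z)$ if and only if $c-\bar c\in24\mathbb Z$.

(b) Let $\Oc_1,\dots,\Oc_n$ be pairwise strictly spacelike double cones, and let $\mathcal U_1,\dots,\mathcal U_n$ be the components of the spacelike complement of their union. Then $\big(\bigvee_k\B(\Oc_k)\big)'=\bigvee_k\B(\mathcal U_k)$.
\end{co}

\begin{proof}
(a) We have $Z(\tau+1)=\epsilon Z(\tau)$ with $\epsilon=e^{-2\pi i(c-\bar c)/24}$. The map $\tau\mapsto-1/(\tau+1)$ has order three and multiplies $Z$ by $\epsilon$. So $\epsilon^3=1$, and both claims follow.

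(b) We use induction, the case $n=2$ being completeness. Order the cones cyclically, with $\mathcal U_k$ between $\Oc_k$ and $\Oc_{k+1}$. If $\Oc_2$ is omitted, then $\mathcal U_1$ and $\mathcal U_2$ merge into one double cone $\mathcal U$. The commutant of the remaining algebras is $\B(\mathcal U)\vee\Pc$, where $\Pc=\bigvee_{k\ge3}\B(\mathcal U_k)$.

The algebra $\Pc$ is localized in a double cone strictly spacelike to $\mathcal U$. By corollary \ref{split} and covariance, $\B(\mathcal U)\vee\Pc\simeq\B(\mathcal U)\bar\otimes\Pc$. The relative commutant of $\B(\Oc_2)$ in this algebra is $(\B(\Oc_2)'\cap\B(\mathcal U))\bar\otimes\Pc$. By completeness,
\begin{equation*}
\B(\Oc_2)'\cap\B(\mathcal U)=(\B(\Oc_2)\vee\B(\mathcal U'))'=\B(\mathcal U_1)\vee\B(\mathcal U_2).\qedhere
\end{equation*}
\end{proof}

\appendix

\section{A crossing identity for spatial derivatives}\label{sA}

For finite weights, the next lemma belongs to the $L^p$-theory of \cite{AM82}. We give a proof because $\wh\psi$ may be infinite.

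\begin{lm}\label{L4}
Let $N$ act on $\Hi$, let $\varphi$ be a faithful normal state on $N$, and let $\wh\psi$ be an n.s.f.\ weight on $N'$. Put $\Delta=d\wh\psi/d\varphi$. Suppose that $\eta$ is in the domain of $\Delta^{1/4}$ and that $Q(\omega_\eta|\varphi)<\infty$. Then $\xi=\Delta^{1/4}\eta$ satisfies $Q(\omega_\xi|\wh\psi)=Q(\omega_\eta|\varphi)$.
\end{lm}

\begin{proof}
Let $\Pc$ be the commutant of $N$ on $\Hi\oplus L^2(N)$, and let $e_1,e_2\in\Pc$ be the projections onto the two summands. The diagonal corners of $\Pc$ are $N'$ and $N^{\mathrm{op}}$, and we give $\Pc$ the weight $\chi=\wh\psi\oplus\varphi$. By \cite[Sec.~IX.3]{Tak03}, we have $\Hi=e_1L^2(\Pc)e_2$, with $N$ acting by right multiplication. Under this identification $\Delta_\chi$ restricts to $\Delta$.

We use Haagerup's spaces $L^p(\Pc)$ \cite{Ter81}. They consist of measurable operators affiliated with the core $(\mathcal C,\tau)$, and $\tr$ denotes the integral on $L^1(\Pc)$. Let $h$ be the density of $\chi$, a non-singular positive operator affiliated with $\mathcal C$. Then $k=he_2$ lies in $L^1(\Pc)$. Moreover, $\Lambda(x)$ is the closure of $xh^{1/2}$, and $\Delta_\chi^{it}\zeta=h^{it}\zeta h^{-it}$.

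Step 1. By hypothesis there is $v\in e_2L^2(\Pc)e_2$ with $\|v\|_2^2=Q(\omega_\eta|\varphi)$ and
\begin{align*}
\tr(\eta^*\eta y)=\tr(vk^{1/4}yk^{1/4})\qquad(y\in e_2\Pc e_2).
\end{align*}
The elements $k^{1/4}yk^{1/4}$ with $y\ge0$ are dense in the positive cone, so $v\ge0$. Thus $\eta^*\eta=k^{1/4}vk^{1/4}$, and we have polar decompositions $\eta=u_1|\eta|$ and $v^{1/2}k^{1/4}=u_2|\eta|$. Put $a=u_1u_2^*v^{1/2}\in e_1L^4(\Pc)e_2$. Since $u_2u_2^*$ is the support of $v$, we get
\begin{align*}
\eta=ak^{1/4},\qquad a^*a=v.
\end{align*}

Step 2. Let $p_n=1_{[1/n,n]}(h)\in\mathcal C$. For $\zeta$ in the domain of $\Delta_\chi^{1/4}$,
\begin{align}
p_n(\Delta_\chi^{1/4}\zeta)p_n=(h^{1/4}p_n)\,\zeta\,(h^{-1/4}p_n).\label{cut}
\end{align}
Indeed, this holds with the exponent $1/4$ replaced by $it$. Both sides continue analytically in the Banach $\mathcal C$-bimodule $L^1(\mathcal C,\tau)+\mathcal C$, into which $L^2(\Pc)$ embeds continuously.

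Taking $\zeta=\eta$ in \eqref{cut} gives $p_n\xi p_m=(h^{1/4}p_n)ap_m$ for all $m\ge n$. Hence $p_n\xi=(h^{1/4}p_n)a$. Now let $x\in\mathfrak n_{\wh\psi}\cap\mathfrak n_{\wh\psi}^*$ and put $w=\Delta_\chi^{1/4}\Lambda(x)$. Taking $\zeta=\Lambda(x)$ gives $p_nwp_n=(h^{1/4}p_n)x(h^{1/4}p_n)$. Therefore
\begin{align*}
a^*p_nwp_na=\xi^*p_nxp_n\xi.
\end{align*}
If $e\in\mathcal C$ is a projection of finite trace, then $p_nae\to ae$ and $p_n\xi e\to\xi e$ in measure. So $ea^*wae=e\xi^*x\xi e$ for all such $e$, and hence $a^*wa=\xi^*x\xi$.

Step 3. Applying $\tr$ gives $\omega_\xi(x)=\bk{aa^*,\Delta_\chi^{1/4}\Lambda(x)}$, where $aa^*\in e_1L^2(\Pc)e_1=L^2(N')$. Thus
\begin{equation*}
Q(\omega_\xi|\wh\psi)=\tr(aa^*aa^*)=\tr(a^*aa^*a)=\|v\|_2^2.\qedhere
\end{equation*}
\end{proof}

\section{An ergodic lemma}\label{sB}

\begin{lm}\label{erg}
Let $\chi$ be an n.s.f.\ weight on $\Pc$. Let $(\alpha_s)_{s\ge0}$ be a pointwise $\sigma$-weakly continuous semigroup of unital injective normal endomorphisms of $\Pc$. Assume:

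(i) $\chi(\alpha_s(x))=\chi(x)$ whenever $x\ge0$ and $\chi(x)<\infty$;

(ii) $\sigma^\chi_t\circ\alpha_s=\alpha_{e^{-2\pi t}s}\circ\sigma_t^\chi$;

(iii) $\bigcap_s\alpha_s(\Pc)=\mathbb C$.\\
If $\nu$ is a normal state with $Q(\nu|\chi)<\infty$, then $\lim_{s\to\infty}Q(\nu\circ\alpha_s|\chi)=\chi(1)^{-1}$.
\end{lm}

\begin{proof}
Write $\Delta=\Delta_\chi$, and let $J$ be the modular conjugation. By (i), $V_s\Lambda(x)=\Lambda(\alpha_s(x))$ defines a semigroup of isometries. The graph of $\Lambda$ is closed for the $\sigma$-weak and weak topologies. So $V_s$ is weakly continuous, and hence strongly continuous.

We first find its fixed vectors. Let $e$ be the projection onto $\mathbb C\Lambda(1)$ if $\chi(1)<\infty$, and let $e=0$ otherwise. Take $x\in\mathfrak n_\chi$. By (iii), every $\sigma$-weak cluster point of $\alpha_s(x)$ as $s\to\infty$ is a scalar. Since $\Lambda$ is closed, every weak cluster point of $V_s\Lambda(x)$ lies in the range of $e$. A fixed vector orthogonal to this range is therefore orthogonal to every $\Lambda(x)$. So $e$ is the projection onto the fixed vectors of $V$, which are also those of $V^*$. Note that $JeJ=e$.

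By (ii), $\Delta^{it}V_s\Delta^{-it}=V_{e^{-2\pi t}s}$. Since $\alpha_s$ preserves adjoints, $\Delta^{1/2}V_s\supset JV_sJ\Delta^{1/2}$. Consider the matrix elements of $\Delta^{iz}V_s\Delta^{-iz}$ between vectors of compact spectral support for $\log\Delta$. They are bounded and holomorphic on the strip $-\frac12\le\operatorname{Im}z\le0$. The Poisson formula at $z=-i/4$ gives $\Delta^{1/4}V_s\supset E_s\Delta^{1/4}$, where
\begin{align*}
E_s&=\int_{\mathbb R}\big(V_{e^{-2\pi t}s}+JV_{e^{-2\pi t}s}J\big)\frac{dt}{\cosh2\pi t}\\
&=\int_0^\infty(V_r+JV_rJ)\frac{s\,dr}{\pi(r^2+s^2)}.
\end{align*}
The last kernel has total mass $\frac12$. Its $L^1$-distance from any fixed translate of itself tends to $0$ as $s\to\infty$. The mean ergodic theorem for the contraction semigroups $V_r^*$ and $JV_r^*J$ therefore gives $E_s^*\to e$ strongly.

Now write $\nu(x)=\bk{v,\Delta^{1/4}\Lambda(x)}$. Then $\nu(\alpha_s(x))=\bk{E_s^*v,\Delta^{1/4}\Lambda(x)}$, so
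\begin{align*}
Q(\nu\circ\alpha_s|\chi)=\|E_s^*v\|^2\longrightarrow\|ev\|^2.
\end{align*}
If $\chi(1)=\infty$, the limit is $0$. Otherwise $\bk{v,\Lambda(1)}=\nu(1)=1$, and the limit is $\chi(1)^{-1}$.
\end{proof}

\end{document}
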